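\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{con}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ini}{in}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{Lex-Plus-Powers Ideals and Betti Numbers over Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eisenbud-Green-Harris conjecture predicts that a homogeneous ideal $I$ of $S=k[x_1,\dots,x_n]$ containing a regular sequence $f_1,\dots,f_c$ has the Hilbert function of a lex-plus-powers ideal $L$. We show that $L$ also bounds infinite free resolutions. The graded Betti numbers of $S/I$ over the complete intersection defined by any subset of the $f_i$ are at most those of $S/L$ over the corresponding monomial complete intersection. This holds for all degrees in characteristic zero and for quadrics over every field, and it extends to quotients of two ideals containing the sequence.
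\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a field and give $S=k[x_1,\dots,x_n]$ its standard grading. By a theorem of Macaulay \cite{Mac}, lex ideals realize all Hilbert functions of homogeneous ideals of $S$. Clements and Lindstr\"om \cite{CL} obtained the same statement modulo pure powers $x_1^{a_1},\dots,x_c^{a_c}$, where $2\leq a_1\leq\cdots\leq a_c$. Eisenbud, Green and Harris proposed that other regular sequences of these degrees give no further Hilbert functions.

\begin{con}[EGH \cite{EGH}]\label{egh}
Every homogeneous ideal of $S$ that contains a regular sequence $f_1,\dots,f_c$ of degrees $a_1,\dots,a_c$ has the Hilbert function of a lex-plus-powers ideal containing $x_1^{a_1},\dots,x_c^{a_c}$.
\end{con}

Caviglia and Maclagan \cite{CM} proved this for rapidly growing degrees. Abedelfatah \cite{Ab} proved it over any field when each $f_i$ is a product of linear forms. Other cases are surveyed in \cite{CDS}. A recent preprint of OpenAI \cite{O1} proves the conjecture in characteristic zero.

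One can ask for more than the Hilbert function. The lex-plus-powers conjecture of Evans (see \cite{FR}) says that the lex-plus-powers ideal has the largest graded Betti numbers over $S$. Mermin and Murai \cite{MM} proved it for monomial regular sequences, and the preprint \cite{O2} proves it in characteristic zero. The ideals in question are also ideals of $S/\langle f_1,\dots,f_c\rangle$, and over this ring their resolutions are usually infinite. For $f_i=x_i^{a_i}$, Gasharov, Hibi and Peeva \cite{GHP} conjectured that lex ideals again have the largest Betti numbers. Murai and Peeva \cite{MP} proved this in characteristic zero.

In this paper we prove such a bound for arbitrary regular sequences, and over all the intermediate rings. For $J\subseteq\{1,\dots,c\}$ put
$$R_J=S/\langle f_j:~j\in J\rangle,\qquad T_J=S/\langle x_j^{a_j}:~j\in J\rangle,$$
where, among forms of equal degree, those indexed by $J$ are listed first. Let $I'\subseteq I$ be homogeneous ideals containing $f_1,\dots,f_c$. Suppose that $k$ has characteristic zero or that all the $f_i$ are quadrics. Theorem \ref{main} states that lex-plus-powers ideals $L'\subseteq L$ with the same Hilbert functions exist and satisfy
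$$\beta^{R_J}_{i,j}(I/I')\leq\beta^{T_J}_{i,j}(L/L')\qquad\text{for all }i,j.$$
The case $J=\emptyset$, $I=S$ is the lex-plus-powers conjecture. The case $J=\{1,\dots,c\}$, $I=S$, $f_i=x_i^{a_i}$ is the theorem of Murai and Peeva. For arbitrary degrees we rely on one result of the preprint \cite{O1}, stated below as Theorem \ref{openai}. The proof for quadrics does not depend on it.

For $c=n$ and fixed degrees, the bound also holds in all but finitely many characteristics. We do not prove it in every positive characteristic when some $a_i>2$, so in that range the theorem of \cite{Ab} is not superseded.

Section 2 collects the definitions and tools. In Section 3 we replace the regular sequence by pure powers without decreasing any of the Betti numbers above. In Section 4 we move from monomial ideals to lex-plus-powers ideals and prove the main theorem. We then deduce bounds for Bass numbers and, for quadrics, an explicit bound and a persistence theorem.

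\section{Background}
Throughout, $f_1,\dots,f_c$ is a homogeneous regular sequence of degrees $2\leq a_1\leq\cdots\leq a_c$, and
$$P=\langle f_1,\dots,f_c\rangle,\qquad Q=\langle x_1^{a_1},\dots,x_c^{a_c}\rangle,\qquad \m=\langle x_1,\dots,x_n\rangle.$$
The unit ideal counts as a homogeneous ideal. For a graded module $M$ over a graded quotient $R$ of $S$, we write $\beta^R(M)$ for the table of the numbers $\beta^R_{i,j}(M)=\dim_k\Tor_i^R(M,k)_j$. We call $j$ the \emph{internal degree}. For monomials, not necessarily of the same degree, $x^\alpha>x^\gamma$ means that the first nonzero entry of $\alpha-\gamma$ is positive. This is the \emph{lex order}.

\begin{defn}
Let $I\supseteq Q$ be a monomial ideal.
\begin{itemize}
\item $I$ is \emph{lex-plus-powers} if $v\in I$ implies $u\in I$ whenever $u>v$ are monomials of the same degree outside $Q$. Such an ideal is determined by its Hilbert function.
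\item $I$ is \emph{stable} if $x_iw/x_m\in I$ whenever $w\in I\setminus Q$ is a monomial, $x_m\mid w$ and $i<m$.
\item A set $J\subseteq\{1,\dots,c\}$ is \emph{admissible} if $l\in J$ whenever $j\in J$, $l<j$ and $a_l=a_j$.
\end{itemize}
\end{defn}

Any subset of the $f_i$ is indexed by an admissible set after we reorder the forms of equal degree.

For two tables we write $\beta\preceq\beta'$ if there are integers $r_{i,j}\geq0$, with $r_{0,j}=0$, such that
$$\beta'_{i,j}-\beta_{i,j}=r_{i,j}+r_{i+1,j}\qquad\text{for all }i\geq0\text{ and all }j.$$
In the language of \cite{Pe}, $\beta$ is obtained from $\beta'$ by \emph{consecutive cancellations}. The relation is transitive and implies $\beta_{i,j}\leq\beta'_{i,j}$. All our complexes vanish in negative homological degrees.

\begin{lem}\label{filter}
Let $C$ be a complex of graded vector spaces over a division ring, of finite dimension in each internal degree. Suppose that $C$ is filtered by graded subcomplexes, and that the filtration is finite in each internal degree. Then
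$$(\dim H_i(C)_j)\preceq(\dim H_i(\operatorname{gr}C)_j).$$
\end{lem}

\begin{proof}
The initial form of a cycle is a cycle. Hence the rank of the $i$-th differential in internal degree $j$ drops by some $r_{i,j}\geq0$ on passing to $\operatorname{gr}C$. The dimensions of the terms do not change.
\end{proof}

Next we recall Tate's method of killing cycles (see \cite{Ta,Av}). Let $E$ be a graded-commutative differential graded (DG) algebra in which odd elements square to zero. Let $w=(w_j)_{j\in J}$ be cycles of homological degree one, and let $X$ be a DG $E$-module. Take divided power variables $\chi_j$ of homological degree two, with the internal degrees of the $w_j$. We denote by $X\{w\}$ the complex $\bigoplus_{\alpha\in\mathbb N^J}X\chi^{(\alpha)}$ with differential
$$\partial(y\chi^{(\alpha)})=(\partial y)\chi^{(\alpha)}+\sum_{j:\,\alpha_j>0}w_jy\,\chi^{(\alpha-\varepsilon_j)},$$
where $\varepsilon_j$ is the $j$-th unit vector. We use two properties.
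\begin{itemize}
\item[(T1)] A quasi-isomorphism $X\to X'$ of DG $E$-modules induces a quasi-isomorphism $X\{w\}\to X'\{w\}$. To see this, filter by $|\alpha|$.
\item[(T2)] An invertible scalar change of the $w_j$ that respects degrees gives an isomorphic complex. To see this, make the same change in the $\chi_j$.
\end{itemize}

Let $\Lambda$ be the exterior algebra over $k$ on $\tau_1,\dots,\tau_n$. For an $R_J$-module $M$, let $M\otimes\Lambda$ be the Koszul complex with $\partial\tau_d=x_d$. Write $f_j=\sum_df_{jd}x_d$ and put $z_j=\sum_df_{jd}\tau_d$ for $j\in J$. Tate's resolution of $k$ over a complete intersection \cite[Theorem 4]{Ta} gives
\begin{equation}\label{tate}
\Tor^{R_J}(M,k)\cong H\big((M\otimes\Lambda)\{z\}\big).
\end{equation}
For $T_J$ this complex is $M\otimes W$, where $W=\bigoplus_\alpha\Lambda\chi^{(\alpha)}$, with differential
\begin{equation}\label{diff}
\partial=\sum_{i=1}^nx_i\otimes\partial_i+\sum_{j\in J}x_j^{a_j-1}\otimes\delta_j.
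\end{equation}
Here $\partial_i$ is the contraction that removes $\tau_i$, and $\delta_j$ lowers $\alpha_j$ by one and multiplies by $\tau_j$ on the left. We give $\tau_i$ the multidegree $\varepsilon_i$ and $\chi_j$ the multidegree $a_j\varepsilon_j$.

The following structure was introduced in \cite{O1}.

\begin{defn}\label{system}
Let $c=n$. Let $D$ be a division ring of finite dimension over a central subfield $K\supseteq k$, and let $N=D[x_1,\dots,x_n]$, with central variables. Let $A$ be a commutative graded subalgebra of $N$ containing $K[x_1,\dots,x_n]$, with $A_0=K$. Elements $t_1,\dots,t_n\in A_1$ form a \emph{triangular system} for $f_1,\dots,f_n$ if:
\begin{itemize}
\item[(a)] the monomials $t^\alpha$, $\alpha\in\mathbb N^n$, form a basis of $N$ as a left $D$-vector space;
\item[(b)] there are $B_{il}\in A_{a_i-a_l}$, with $B_{ii}\neq0$, and $C_{id}\in A_{a_i-1}$ such that
$$t_i^{a_i}=\sum_{l\leq i}B_{il}f_l+\sum_{d>i}C_{id}t_d\qquad(1\leq i\leq n).$$
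\end{itemize}
\end{defn}

\begin{thm}[{\cite[Theorem 1.1]{O1}}]\label{openai}
If $k=\mathbb C$, then every homogeneous regular sequence $f_1,\dots,f_n$ of degrees $2\leq a_1\leq\cdots\leq a_n$ has a triangular system.
\end{thm}

\section{Passing from a regular sequence to pure powers}
We first construct triangular systems for quadrics over an arbitrary field. The domain property used below is classical for enveloping algebras of finite global dimension (compare \cite{AL}). The last paragraph of the proof follows \cite[Section 2]{O1}.

\begin{lem}\label{quadrics}
Let $f_1,\dots,f_n$ be a regular sequence in which $f_1,\dots,f_c$ are quadrics and $f_i=x_i^b$ for $i>c$, where $b\geq2$. Then it has a triangular system.
\end{lem}

\begin{proof}
For $l\leq c$ put $g_l=f_l(x_1,\dots,x_c,0,\dots,0)$. These forms are a regular sequence in $k[x_1,\dots,x_c]$. Let $U$ be the Clifford algebra of the quadratic form $\sum_ly_lg_l$ over $k[y_1,\dots,y_c]$. It is free of rank $2^c$, and its generators $\xi_1,\dots,\xi_c$ satisfy
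\begin{equation}\label{cliff}
(x_1\xi_1+\cdots+x_c\xi_c)^2=y_1g_1+\cdots+y_cg_c.
\end{equation}
With $\deg\xi_i=1$ and $\deg y_l=2$, the Hilbert series of $U$ is $(1-s)^{-c}$.

The ring $k[x_1,\dots,x_c]/\langle g_1,\dots,g_c\rangle$ is Koszul, with Hilbert series $(1+s)^c$. So its quadratic dual has Hilbert series $(1-s)^{-c}$ and finite global dimension \cite[Chapter 2]{PP}. By \eqref{cliff} the quadratic dual maps to $U$. The map is onto, because the linear independence of the $g_l$ allows us to solve \eqref{cliff} for the $y_l$. Comparing Hilbert series, we see that it is an isomorphism.

Let $U'$ be the ordinary tensor product over $k$ of $c$ copies of $U$. It is finite and free over the central polynomial ring $Z=k[y_{il}]$, and $k$ has a finite free resolution over it. Hence every finitely generated graded right $U'$-module has a finite free resolution, and so its $Z$-rank is a multiple of that of $U'$. If $u\in U'$ is homogeneous and nonzero, then $uU'$ has positive rank, hence full rank. The kernel of left multiplication by $u$ therefore has rank zero, so it vanishes. Thus $U'$ is a domain, and $D=U'\otimes_ZK$ is a division ring, where $K=k(y_{il})$.

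For $i\leq c$ let $t_i$ be the copy of $\sum_lx_l\xi_l$ coming from the $i$-th factor. For $i>c$ let $t_i=x_i$. These elements commute, and we put $A=K[x,t]$. We have $t_i^2=\sum_ly_{il}g_l$ for $i\leq c$, and all minors of $(y_{il})$ are nonzero. Gaussian elimination, starting from the last row, gives
$$t_i^2=\sum_{l\leq i}B_{il}g_l+\sum_{i<d\leq c}\lambda_{id}t_d^2$$
with coefficients in $K$ and $B_{ii}\neq0$. Since $g_l-f_l\in\langle x_{c+1},\dots,x_n\rangle$, condition (b) follows.

The module $N$ is finite and free over $K[x]$. So $A$ is finite over $K[x]$, and $N$ is a Cohen-Macaulay $A$-module of dimension $n$. By (b) the ideal of $A$ generated by the $t_i$ contains all the $f_i$. Hence the $t_i$ are a system of parameters, and they are regular on $N$. Comparing Hilbert series gives $N/\sum_iNt_i=D$. So the $t^\alpha$ span $N$ over $D$, and counting them in each degree gives (a).
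\end{proof}

Now let $c=n$ and fix a triangular system. In the rest of this section we order $\mathbb Z^n$ by comparing the last coordinates first. Let $I\supseteq P$ be a homogeneous ideal, so that $NI=D\otimes_kI$ is a two-sided ideal of $N$. Expand each nonzero homogeneous element of $NI$ in the basis $t^\alpha$ and take its least exponent $\alpha$. Let $\ini(I)\subseteq S$ be the span of the monomials $x^\alpha$ obtained in this way.

As observed in \cite{O1}, $\ini(I)$ is an ideal containing $Q$ with the Hilbert function of $I$. Indeed, right multiplication by $t_d$ adds $\varepsilon_d$ to all exponents, elimination over $D$ gives the dimensions, and $t_i^{a_i}-\sum_{d>i}C_{id}t_d\in NI$ has least exponent $a_i\varepsilon_i$.

The $t_i$ need not be central in $N$, so this is not a flat degeneration of rings. Nevertheless it controls resolutions over each $R_J$. For $J=\emptyset$ and $I=S$, a transfer of this kind is the method of \cite{O2}. Our use of DG modules over a Koszul complex comes from Avramov and Buchweitz \cite{AB}.

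\begin{prop}\label{transfer}
If $P\subseteq I'\subseteq I$ are homogeneous ideals and $J$ is admissible, then
$$\beta^{R_J}(I/I')\preceq\beta^{T_J}\big(\ini(I)/\ini(I')\big).$$
\end{prop}

\begin{proof}
Put $M=I/I'$ and $X=N\otimes_SM=NI/NI'$. The ring $D$ acts on $X$ from the left and $A$ acts from the right. Form Koszul complexes over $A$ with $\partial\tau_d=t_d$, and for $j\in J$ put
$$\zeta_j=t_j^{a_j-1}\tau_j-\sum_{d>j}C_{jd}\tau_d.$$
Then $\partial\zeta_j=\sum_{l\leq j}B_{jl}f_l$, which annihilates $X$. So $\mathcal C=(X\otimes\Lambda)\{\zeta\}$ is a complex of left $D$-vector spaces.

\medskip\noindent\textbf{\emph{Claim:}} $\dim_DH_i(\mathcal C)_j=\beta^{R_J}_{i,j}(M)$ for all $i,j$.

\medskip\noindent\emph{Proof of the claim:} Let $E=S[e_1,\dots,e_n]$ be the Koszul complex with $\partial e_l=f_l$. Regard $M$ as a DG $E$-module on which the $e_l$ act as zero. Choose a graded quasi-isomorphism $G\to M$ of DG $E$-modules in which $G$ is a complex of free $S$-modules; a semifree resolution will do \cite[Section 2.2]{Av}. Put $\overline G=G/\m G$.

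The complex $Y=(N\otimes\Lambda)\otimes_SG$ is a DG module over the Koszul algebra $A[e,\tau]$, and the elements
$$w_j=\zeta_j-\sum_{l\leq j}B_{jl}e_l\qquad(j\in J)$$
are cycles of this algebra. There are $D$-linear maps of DG $A[e,\tau]$-modules
$$X\otimes\Lambda\longleftarrow Y\longrightarrow D\otimes_k\overline G.$$
The left map is a quasi-isomorphism, because $N$ is flat over $S$ and forming a Koszul complex preserves quasi-isomorphisms. By Definition \ref{system}(a), the complex $N\otimes\Lambda$ resolves $N/N_{>0}=D$. Since $G$ consists of free $S$-modules, the right map is a quasi-isomorphism as well.

On the left, $w_j$ acts as $\zeta_j$. On the right, the $\tau_d$ and $A_{>0}$ act as zero, so $w_j$ acts as
$$-\sum_{l\leq j,\ a_l=a_j}B_{jl}e_l.$$
All indices $l$ in this sum lie in $J$, because $J$ is admissible. These elements therefore arise from $(e_j)_{j\in J}$ by an invertible triangular change over $K$. By (T1) and (T2),
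$$H(\mathcal C)\cong D\otimes_kH\big(\overline G\{(e_j)_{j\in J}\}\big).$$
Now repeat the argument with $S$ in place of $N$ and $A$, with $x_d$ in place of $t_d$, and with the cycles $z_j-e_j$ in place of $w_j$. By \eqref{tate} it gives $\Tor^{R_J}(M,k)\cong H(\overline G\{(e_j)_{j\in J}\})$. The claim follows.

\medskip
For $\gamma\in\mathbb Z^n$ let $N^\gamma$ be the left $D$-span of the $t^\alpha$ with $\alpha\geq\gamma$. Every vector of $\mathbb N^n$ is $\geq0$, so $N^\gamma=\sum_{\alpha\geq\gamma}Nt^\alpha$. Since $A$ commutes with the $t^\alpha$, we get
$$N^\gamma A\subseteq N^\gamma,\qquad N^\gamma t_d\subseteq N^{\gamma+\varepsilon_d}.$$
The induced filtration of $X$ has $\operatorname{gr}X=D\otimes_k(\ini(I)/\ini(I'))$, with $t_d$ acting as $x_d$.

Extend the filtration to $\mathcal C=X\otimes W$ by adding the multidegrees of $W$. The terms $\tau_d\mapsto t_d$ and $\chi_j\mapsto t_j^{a_j-1}\tau_j$ of the differential respect it. The term $\chi_j\mapsto C_{jd}\tau_d$ raises it by at least $\varepsilon_d-a_j\varepsilon_j$, which is positive because $d>j$. So $\operatorname{gr}\mathcal C$ is the complex \eqref{diff} of $\ini(I)/\ini(I')$, tensored with $D$. Lemma \ref{filter} and the claim complete the proof.
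\end{proof}

\section{The main result}
We need two lemmas on monomial ideals. In both of them $c=n$ and an admissible set $J$ is fixed. Put $\sigma=\sum_i(a_i-1)$, so that $Q$ contains all forms of degree greater than $\sigma$.

Number the monomials of each degree $1,2,3,\dots$ in increasing lex order. The \emph{weight} of a monomial ideal is the sum of the numbers of its monomials of degree at most $\sigma$. By a \emph{pair} we mean two monomial ideals $I'\subseteq I$ containing $Q$. An \emph{improvement} of it is a pair $\widetilde I'\subseteq\widetilde I$ that has the same two Hilbert functions, has larger total weight, and satisfies
$$\beta^{T_J}(I/I')\preceq\beta^{T_J}(\widetilde I/\widetilde I').$$

The first lemma is a noncommutative version of the deformations by roots of unity in \cite{MM,MP}.

\begin{lem}\label{stable}
Suppose that $k$ is algebraically closed and that each $a_m$ is either equal to $2$ or nonzero in $k$. If one of the ideals of a pair is not stable, then the pair has an improvement.
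\end{lem}

\begin{proof}
Choose $i<m$ for which stability fails, and put $a=a_m$. Let $q=-1$ if $a=2$, and let $q$ be a primitive $a$-th root of unity otherwise. Then $[r]=1+q+\cdots+q^{r-1}$ is nonzero for $0<r<a$, and $[a]=0$.

The algebra generated by $\xi,\eta$ with $\eta\xi=q\xi\eta$ is a domain, finite over the central subring $k[\xi^a,\eta^a]$. Let $D$ be its division ring of fractions and let $K=k(\xi^a,\eta^a)$. Put $t_m=\xi x_m+\eta x_i$, and $t_l=x_l$ for $l\neq m$. By the $q$-binomial theorem,
$$t_m^a=\xi^ax_m^a+\eta^ax_i^a.$$
Since $a\geq a_i$, condition (b) of Definition \ref{system} holds for the pure powers, with $A=K[x,t]$.

Fix $p\geq0$ and a monomial $w$ in the variables other than $x_i,x_m$. For $0\leq r\leq p$ put
$$b_r=wx_i^{p-r}x_m^r,\qquad b'_r=wx_i^{p-r}t_m^r.$$
Then $b_0>b_1>\cdots>b_p$ in lex order, and
\begin{equation}\label{shear}
b'_r=\xi^rb_r+[r]\,\xi^{r-1}\eta\,b_{r-1}+(\text{terms in }b_0,\dots,b_{r-2}).
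\end{equation}
This proves condition (a). By Proposition \ref{transfer}, it remains to compare the weights of $\ini(I')$ and $\ini(I)$ with those of $I'$ and $I$. The argument is the same for both ideals, so we give it for $I$.

Let $F=\{r:~b_r\in I\}$, and let $V$ be the left $D$-span of the $b_r$ with $r\in F$. The ideal $NI$ is the direct sum of these spaces over all $w$ and $p$. Hence $F'=\{r:~b_r\in\ini(I)\}$ is the set of least indices of nonzero elements of $V$ in the basis $b'$. Let $V_{\leq r}$ and $V_{\geq r}$ be the intersections of $V$ with the spans of $b'_0,\dots,b'_r$ and of $b'_r,\dots,b'_p$, respectively. By \eqref{shear} and elimination,
$$\dim V_{\leq r}=|F\cap[0,r]|,\qquad \dim V_{\geq r}=|F'\cap[r,p]|.$$
Since $V_{\leq r}\cap V_{\geq r+1}=0$ and $|F|=|F'|$, we get $|F\cap[0,r]|\leq|F'\cap[0,r]|$ for all $r$. So replacing $F$ by $F'$ increases the weight, unless $F'=F$.

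Suppose that $F'=F$, and let $r\in F$ with $0<r<a$. Then $\dim V_{\leq r}+\dim V_{\geq r}=\dim V+1$, so $b'_r\in V$. By \eqref{shear}, $r-1\in F$. As stability fails for $i$ and $m$, we must have $F'\neq F$ for some $w$ and $p$ in one of the two ideals.
\end{proof}

The second lemma fills a gap in the lex order by means of binomials, an idea used by Peeva and Stillman \cite{PS} and by Murai and Peeva \cite{MP}. We realize this step by an automorphism of the complex \eqref{diff}, which lets us treat every $J$ and both ideals at once.

\begin{lem}\label{exchange}
If both ideals of a pair are stable and one of them is not lex-plus-powers, then the pair has an improvement.
\end{lem}

\begin{proof}
We work in $T=S/Q$ and regard $I'$ and $I$ as ideals of $T$. An \emph{inversion} consists of two nonzero monomials of the same degree such that one of the ideals contains the smaller monomial but not the larger. Let $m$ be minimal such that there is an inversion whose monomials have the same exponents in $x_{m+1},\dots,x_n$.

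Write nonzero monomials as $wx_m^ly$, where the \emph{head} $w$ involves only $x_1,\dots,x_{m-1}$, and $y$ involves only $x_{m+1},\dots,x_n$. For heads $u>v$, call $(u,v)$ \emph{bad} if $ux_m^py$ and $vx_m^ly$ form an inversion for some $p,l,y$. Choose a bad $(u,v)$ with $u$ as large as possible and, for this $u$, with $v$ as small as possible.

\medskip\noindent\textbf{\emph{Claim:}} $r=\deg v-\deg u$ is positive.

\medskip\noindent\emph{Proof of the claim:} Suppose not. Take $p,l,y$ and an ideal of the pair that contains $vx_m^ly\neq0$ but not $ux_m^py$, where $l-p=\deg u-\deg v\geq0$. List the variables of $u$, with multiplicity, by increasing index, and let $u_0$ be the product of the first $\deg v$ of them. Since $u>v$, we have $u_0\geq v$. By the minimality of $m$, the ideal contains $u_0x_m^ly$. By stability we may replace $l-p$ factors $x_m$ by the variables of $u/u_0$. So the ideal contains $ux_m^py$, a contradiction.

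\medskip
The heads form a basis of $T$ over its subalgebra generated by $x_m,\dots,x_n$. Define $\varphi:T\to T$, linear over this subalgebra, by $\varphi(v)=ux_m^{r-1}$ and $\varphi(w)=0$ for the other heads $w$. Put $\psi=x_m\varphi$. Then $\psi$ preserves degrees and $\psi^2=0$. We show that, for $\mathfrak a\in\{I',I\}$,
\begin{equation}\label{keep}
x_i^p\varphi(\mathfrak a)+\varphi(x_i^p\mathfrak a)\subseteq\mathfrak a\cap\ker\psi\qquad(i<m,\ p\geq1).
\end{equation}
The monomials on the left have head $x_i^pu$ or $u$. These heads differ from $v$, so $\psi$ kills them. For membership in $\mathfrak a$ it is enough to take $p=1$ and a nonzero monomial $w\in\mathfrak a$.
\begin{itemize}
\item If $x_i\varphi(w)\neq0$, then $w=vx_m^ly$ and $x_i\varphi(w)=x_iux_m^{l+r-1}y$. These have the same degree. Since $x_iu>u$, the choice of $u$ shows that $(x_iu,v)$ is not bad. So $x_i\varphi(w)\in\mathfrak a$.
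\item If $\varphi(x_iw)\neq0$, then $w=(v/x_i)x_m^ly$ and $\varphi(x_iw)=ux_m^{l+r-1}y$. These have the same degree. Since $v/x_i<v$, the choice of $v$ shows that $(u,v/x_i)$ is not bad. So $\varphi(x_iw)\in\mathfrak a$.
\end{itemize}

On the complex $T\otimes W$ of \eqref{diff}, let $h=\varphi\otimes\tau_m$, where $\tau_m$ acts by left multiplication. The operator $\tau_m$ anticommutes with all $\delta_j$ and with $\partial_i$ for $i\neq m$, while $\partial_m\tau_m+\tau_m\partial_m=1$. Also $\varphi$ commutes with $x_m,\dots,x_n$. Therefore
\begin{equation}\label{homotopy}
\partial h+h\partial=\psi\otimes1+\sum_{i<m}[x_i,\varphi]\otimes\partial_i\tau_m+\sum_{j\in J,\ j<m}[x_j^{a_j-1},\varphi]\otimes\delta_j\tau_m,
\end{equation}
where the brackets denote commutators. This chain map preserves the internal degree and shifts the multidegree by the nonzero exponent vector of $ux_m^r/v$. So it is nilpotent in each internal degree, and $\Phi=1+\partial h+h\partial$ is an automorphism of the complex.

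Put $\mathfrak a^*=(1+\psi)\mathfrak a$. This space contains $\mathfrak a\cap\ker\psi$. By \eqref{keep} and \eqref{homotopy}, $\Phi$ maps $\mathfrak a\otimes W$ into $\mathfrak a^*\otimes W$, and by counting dimensions it maps onto it. Hence the spaces $\mathfrak a^*\otimes W$ are subcomplexes, and $\Phi$ induces an isomorphism of complexes
$$(I/I')\otimes W\cong(I^*/I'^*)\otimes W.$$

As $w$ runs over the nonzero monomials of $\mathfrak a$, we get a basis of $\mathfrak a^*$ by taking $w$ if $\psi(w)\in\mathfrak a$, and $w+\psi(w)$ otherwise. In the second case $\psi(w)>w$. The leading monomials of these basis elements are distinct. Let $\widetilde{\mathfrak a}$ be their span.

Filter $T\otimes W$ by multidegree in lex order. The associated graded complex of $\mathfrak a^*\otimes W$ is $\widetilde{\mathfrak a}\otimes W$. In particular $\widetilde I'\subseteq\widetilde I$, and both are ideals because $\partial(w\otimes\tau_i)=x_iw$. Lemma \ref{filter} gives $\beta^{T_J}(I/I')\preceq\beta^{T_J}(\widetilde I/\widetilde I')$. Since $(u,v)$ is bad, at least one monomial has been replaced by a larger one, so the total weight has increased.
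\end{proof}

\begin{thm}\label{main}
Let $f_1,\dots,f_c$ be a homogeneous regular sequence in $S$ of degrees $2\leq a_1\leq\cdots\leq a_c$. Suppose that $k$ has characteristic zero, or that $a_c=2$. Let $I'\subseteq I$ be homogeneous ideals containing the sequence. Then there are lex-plus-powers ideals $L'\subseteq L$ with the Hilbert functions of $I'$ and $I$, and
$$\beta^{R_J}(I/I')\preceq\beta^{T_J}(L/L')$$
for every admissible $J$. In particular, for all $i$ and $j$,
$$\beta^{R_J}_{i,j}(S/I)\leq\beta^{T_J}_{i,j}(S/L)\qquad\text{and}\qquad\beta^{S/P}_{i,j}(I/P)\leq\beta^{S/Q}_{i,j}(L/Q).$$
\end{thm}

\begin{proof}
Field extensions preserve Hilbert functions and Betti numbers. In characteristic zero the data are defined over a finitely generated subfield, which embeds in $\mathbb C$, so we may take $k=\mathbb C$. In the other case we may take $k$ algebraically closed. After a linear change of coordinates, $f_1,\dots,f_c,x_{c+1},\dots,x_n$ is a regular sequence.

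Choose an integer $b>a_c$ that is nonzero in $k$, and extend the sequence by $f_i=x_i^b$ for $i>c$. The set $J$ remains admissible. The extended sequence has a triangular system, by Theorem \ref{openai} or Lemma \ref{quadrics}. Apply Proposition \ref{transfer} to $I'+\m^b\subseteq I+\m^b$, and then apply Lemmas \ref{stable} and \ref{exchange} as long as possible. The weight is bounded, so the process stops. It ends with ideals $L'_{(b)}\subseteq L_{(b)}$ that are lex-plus-powers for the extended degree sequence, have the Hilbert functions of $I'+\m^b$ and $I+\m^b$, and satisfy
$$\beta^{R_J}\big((I+\m^b)/(I'+\m^b)\big)\preceq\beta^{T_J}(L_{(b)}/L'_{(b)}).$$

In degree $d<b$, the ideal $L_{(b)}$ is spanned by $Q_d$ and the $\dim I_d-\dim Q_d$ largest monomials outside $Q_d$. This space depends on neither $b$ nor $J$. As $b$ can be arbitrarily large, these spaces form a lex-plus-powers ideal $L$ with the Hilbert function of $I$. We obtain $L'\subseteq L$ in the same way. In internal degree $j$, the complex in \eqref{tate} involves only the components of $M$ of degree at most $j$. Taking $b>j$ therefore gives the required relation in internal degree $j$.

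The last two inequalities follow by applying the result to $I\subseteq S$ and to $P\subseteq I$.
\end{proof}

The bounds are sharp for all Hilbert functions that occur, since they are attained when $f_i=x_i^{a_i}$, $I=L$ and $I'=L'$. Duality gives the same bounds for Bass numbers.

\begin{cor}
In Theorem \ref{main}, suppose that $c=n$. Then for all $i$ and $j$,
$$\dim_k\Ext^i_{R_J}(k,I/I')_j\leq\dim_k\Ext^i_{T_J}(k,L/L')_j.$$
\end{cor}

\begin{proof}
The rings $S/P$ and $S/Q$ are Gorenstein of socle degree $\sigma$. So, up to the same shift, the $k$-duals of $I/I'$ and $L/L'$ are $(P:I')/(P:I)$ and $(Q:L')/(Q:L)$. Moreover $P:I$ and $Q:L$ have the same Hilbert function. Put $\mu=\prod_ix_i^{a_i-1}$. A monomial $w\notin Q$ lies in $Q:L$ exactly when $\mu/w\notin L$, so $Q:L$ is lex-plus-powers. The same holds for $I'$ and $L'$. Since $\Ext^i(k,M)$ is dual to $\Tor_i(k,M^\vee)$, where $M^\vee$ is the $k$-dual of $M$, the result follows from Theorem \ref{main}.
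\end{proof}

For quadrics the bound is explicit, and it yields a persistence theorem. The case of the squares of the variables is in \cite{GMP}. Write $m(u)$ for the largest index of a variable dividing a monomial $u$.

\begin{cor}\label{explicit}
Let $k$ be any field, let $f_1,\dots,f_n$ be a regular sequence of quadrics, and put $R=S/P$. Let $I\supseteq P$ be a proper homogeneous ideal with lex-plus-powers ideal $L$. Let $G_d$ be the set of minimal monomial generators of $L/Q$ of degree $d$.
\begin{itemize}
\item[(a)] For all $i$ and $d$,
$$\beta^R_{i,i+d}(I/P)\leq\sum_{u\in G_d}\binom{m(u)+i-1}{i}.$$
\item[(b)] Suppose that $I/P$ is generated in degree $d$ and has minimal growth in degree $d+1$, that is, $G_{d+1}=\emptyset$. Then $G_e=\emptyset$ for all $e>d$, the resolution of $I/P$ over $R$ is linear, and equality holds in \textup{(a)}.
\end{itemize}
\end{cor}

\begin{proof}
(a). Order the generators of $L/Q$ by increasing degree, and within each degree by decreasing lex order. In $S/Q$, the colon of the earlier generators by $u$ is $\langle x_1,\dots,x_{m(u)}\rangle$. The quotient by this ideal has a linear resolution with Betti numbers $\binom{m(u)+i-1}{i}$. The iterated mapping cone is minimal, because the degrees of the generators do not decrease. So the right side of (a) equals $\beta^{S/Q}_{i,i+d}(L/Q)$, and Theorem \ref{main} applies.

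(b). Suppose that $e>d$ is minimal with $G_e\neq\emptyset$. Then $e\geq d+2$ and $G_{e-1}=\emptyset$, so $\beta^{S/Q}_{1,e}(L/Q)=0$. No consecutive cancellation can then lower $\beta^{S/Q}_{0,e}(L/Q)$. Hence $I/P$ has a minimal generator of degree $e$, a contradiction. So $L/Q$ has a linear resolution, and its table admits no cancellation at all.
\end{proof}

\begin{cor}
Fix $c=n$ and the degrees $a_1,\dots,a_n$. The conclusion of Theorem \ref{main} holds over every field whose characteristic lies outside a finite set of primes depending only on these data.
\end{cor}

\begin{proof}
There are finitely many choices for $J$ and for the two Hilbert functions, so we fix them. The triples $((f_i),I',I)$ are parametrized by a scheme of finite type over $\mathbb Z$. It is a closed subscheme of a product of Grassmann bundles over the open set of regular sequences.

Over an affine open set $\operatorname{Spec}B$, the graded dual of the complex in \eqref{tate} is a finitely generated module over a polynomial ring over $B$, whose variables are dual to the $\chi_j$. Its differential is linear over this ring. Apply generic freeness to the cokernel of the differential, and use Noetherian induction. This divides the parameter scheme into finitely many integral strata, on each of which the whole table $\beta^{R_J}(I/I')$ is constant.

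Exclude the finitely many primes that are the characteristic of the generic point of a stratum. Every remaining triple then has the Hilbert functions and the table of a triple in characteristic zero, to which Theorem \ref{main} applies. The resulting monomial ideals $L'\subseteq L$ are defined over $\mathbb Z$. By generic freeness again, $\beta^{T_J}(L/L')$ equals its value in characteristic zero outside finitely many further primes.
\end{proof}

The remaining characteristics are left open.

\begin{con}
The conclusion of Theorem \ref{main} holds for all degrees over every field.
\end{con}

\begin{exa}
Let $I$ contain a regular sequence of five quadrics in five variables, and let $S/I$ have Hilbert function $(1,5,8,3)$, as in one of the examples of \cite{Ab}. Then
$$L=Q+\langle x_1x_2,~x_1x_3,~x_1x_4x_5,~x_2x_3x_4\rangle.$$
By Corollary \ref{explicit},
$$\beta^R_{i,i+2}(I/P)\leq(i+1)+\binom{i+2}{2},\qquad\beta^R_{i,i+3}(I/P)\leq\binom{i+3}{3}+\binom{i+4}{4},$$
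and all other Betti numbers of $I/P$ over $R$ vanish. The first bound is quadratic in $i$. Starting from the Betti numbers over $S$, the usual change of rings estimate gives only a bound of order $i^4$ for the same strand.
\end{exa}

\begin{exa}
The ordering convention on $J$ is necessary. Let $n=2$, $f_i=x_i^2$ and $J=\{2\}$. The ideal $I=\langle x_1^2,x_2\rangle$ has $L=\langle x_1,x_2^2\rangle$. Over $S/\langle x_2^2\rangle$ the module $S/L$ has projective dimension one, while $S/I$ has infinite projective dimension.
\end{exa}

\end{document}
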